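\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\RR{\mathbb R}
\def\HH{\mathbb H}
\def\cp{\mathbb{CP}^2}
\def\cpb{\overline{\mathbb{CP}^2}}
\def\Ro{\mathring R}
\def\gS{g_{\mathrm S}}
\def\vol{\operatorname{vol}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\begin{document}

\title{Stable Existence of Einstein Metrics and Non-Singular Ricci Flows on Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed oriented smooth $4$-manifold admits an Einstein metric, and hence a non-singular solution of the normalized Ricci flow, after connected sum with suitably many copies of $\cp$ and $\cpb$. For a spin manifold of signature zero, copies of $S^2\times S^2$ suffice. Nothing is assumed about the fundamental group or the smooth structure.

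The metrics have negative scalar curvature, and each of the resulting manifolds carries infinitely many of them. They are obtained by gluing Schwarzschild instantons into Dehn fillings of hyperbolic manifolds.
\end{abstract}

\section{Introduction}

On a closed $4$-manifold, the normalized Ricci flow is the equation
$$\partial_t g=-2Ric_g+\tfrac12\bar s_g\,g,$$
where $\bar s_g$ is the average of the scalar curvature $s_g$. Following Hamilton \cite{ha}, one calls a solution \emph{non-singular} when it is defined for all $t\ge0$ and its curvature stays bounded. The stationary solutions are the Einstein metrics.

Many obstructions to such solutions are known. When the Yamabe invariant is negative, the Hitchin--Thorpe inequality and its Seiberg--Witten refinements extend from Einstein metrics to non-singular solutions \cite{fzz,is}. Ishida and \c Suvaina \cite{isu} used this to exclude non-singular solutions on manifolds with any prescribed finitely presented fundamental group. They also excluded invariant solutions for certain free actions on connected sums of $\cp$ and $\cpb$.

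Existence theorems have required special topology. Negative Einstein metrics come from locally symmetric spaces, from K\"ahler surfaces \cite{be}, and from long Dehn fillings \cite{an,ba} and branched covers \cite{fp} of hyperbolic manifolds. Positive ones have recently been found on infinitely many manifolds with torus actions \cite{oz,ls,bl,cs}. By contrast, Taubes \cite{ta} proved that \emph{every} closed oriented $4$-manifold has an anti-self-dual metric once enough copies of $\cpb$ are added. Our first main result is the analogue for the Einstein equation. Manifolds are smooth and connected, and $\tau$ denotes the signature.

\begin{main}\label{A}
Let $M$ be any closed oriented $4$-manifold. For all sufficiently large $p,q$ with $q-p=\tau(M)$, the manifold
$$M\,\#\,p\,\cp\,\#\,q\,\cpb$$
carries Einstein metrics with $Ric=-3g$ of infinitely many different volumes. In particular, it admits non-singular solutions of the normalized Ricci flow.
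\end{main}

Thus every obstruction to Einstein metrics or non-singular solutions, known or not, disappears under this stabilization. Theorem \ref{A} follows from our second main result.

\begin{main}\label{B}
Let $M$ be a closed oriented $4$-manifold with $\tau(M)=0$. Suppose that $M$ is spin, or that its universal cover is not spin. For all sufficiently large $k$, the manifold $M\#k(S^2\times S^2)$ carries Einstein metrics with $Ric=-3g$ of infinitely many different volumes.
\end{main}

For example, $M$ may be $T^4$, a homology $4$-sphere, or the product of a circle with any closed oriented $3$-manifold.

Section \ref{analysis} contains the analysis. We start from the Dehn fillings of Anderson \cite{an} and Bamler \cite{ba}, choose the slopes so that the core tori contain very short circles, and perform surgery on these circles with the Schwarzschild metric. Section \ref{hyp} builds hyperbolic manifolds adapted to $M$. It uses ideas from the strict hyperbolization of Charney and Davis \cite{cd}, from the reflection argument of Scott in the form of \cite{alr}, and from the $24$-cell constructions of \cite{km}. Dominating a manifold by embedding a copy of its spine in a hyperbolic manifold is an idea used in dimension three by Liu and Sun \cite{lsu}. Domination of $4$-manifolds by hyperbolic ones, with uncontrolled degree, is due to Gaifullin \cite{ga}. Section \ref{proofs} combines the two parts by means of Kreck's stable classification \cite{kr}. Section \ref{related} gives related results.

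\section{Einstein metrics on filled hyperbolic manifolds}\label{analysis}

Let $X$ be an oriented complete hyperbolic $4$-manifold of finite volume, with at least one cusp. Suppose that each cusp section $T$ is given as a bundle of flat $2$-tori over a circle, whose monodromy has linear part $\pm1$. For $T=T^3$ this is the choice of a rank two summand of $\pi_1T$. Let $\gamma,\beta$ be a basis of the lattice of the fibre.

The Dehn filling $D(\gamma)$ is obtained from $T\times[0,1]$ by collapsing the $\gamma$-circles in $T\times0$. Let $C(\gamma,\beta)$ be the result of surgery on a $\beta$-circle in its core, with the translation invariant framing. Attaching $C(\gamma,\beta)$ to the cusp kills exactly the fibre lattice in $\pi_1$. Given a spin structure on $T$, we call $\gamma$ \emph{bounding} if the structure extends over $D(\gamma)$. If $\gamma$ is bounding, so is exactly one of $\beta$ and $\beta+\gamma$. The following is a standard fact about torus actions, cf.\ \cite{pao}.

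\begin{lem}\label{caps}
The two framings of the $\beta$-circle in $D(\gamma)$ give $C(\gamma,\beta)$ and $C(\gamma,\beta+\gamma)$. Relative to the boundary,
$$C(\gamma,\beta)\cong C(\beta,\gamma)\cong C(\gamma+2\beta,\beta).$$
If $\gamma$ and $\beta$ are bounding, the spin structure extends over $C(\gamma,\beta)$.
\end{lem}

\begin{proof}
The space $C(\gamma,\beta)$ is a torus bundle over an annulus, with $\gamma$ collapsed over one half of the inner circle and $\beta$ over the other half. A half turn of the inner circle exchanges the halves. Adding $\gamma$ to $\beta$ changes the framing by one twist, and $\pi_1SO(3)=\ZZ_2$. The assertions follow.
\end{proof}

\begin{thm}\label{glue}
Choose $\gamma,\beta$ at every cusp of $X$, and choose a subset of the cusps. Let $Z_L$ be obtained by attaching $C(\gamma+L\beta,\beta)$ to these cusps and $D(\gamma+L\beta)$ to the others. For all large integers $L$, the manifold $Z_L$ has a metric with $Ric=-3g$ and volume $\vol X-(c+o(1))L^{-3}$, where $c>0$.
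\end{thm}

We use the operators $\delta,\delta^*,\Ro$ of \cite{be}, and put $P=\nabla^*\nabla-2\Ro$. The Schwarzschild metric is the Ricci-flat metric on $\RR^2\times S^2$ given by
$$\gS=v\,dt^2+v^{-1}dr^2+r^2g_{S^2},\qquad v=1-2/r,$$
where $t\in\RR/8\pi\ZZ$, $x\in\RR^3$ and $r=|x|\ge2$. The functions $u_a=(r-1)x_a/r$ are harmonic. Hence the tensors $\kappa_a=\nabla^2u_a=O(r^{-2})$ are trace-free and divergence-free, and $P\kappa_a=0$. A tensor has \emph{finite energy} if $\int|\nabla h|^2+r^{-2}|h|^2<\infty$. Results close to the next lemma appear in \cite{cdk,aa}.

\begin{lem}\label{schw}
The finite energy solutions of $Ph=0$ for $\gS$ are spanned by $\kappa_1,\kappa_2,\kappa_3$.
\end{lem}

\begin{proof}
The trace and divergence of $h$ are harmonic, and vanish by integration by parts. By elliptic estimates, $h$ and $\nabla h$ tend to zero at infinity. We may assume that $h$ has spherical harmonic degree $j$ and is of even (polar) or odd (axial) type. Put $N=j(j+1)$. With $e_t,e_r$ the unit covectors, write
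$$h=k(r^2g_{S^2}-e_t^2-e_r^2)+b(e_r^2-e_t^2)+2c\,e_te_r+2\xi e_t+2\eta e_r+\sigma ,$$
where $\xi,\eta,\sigma$ are tangent to the spheres and $\sigma$ is trace-free. Put $z=b-2k$. The operator $2r^2\Ro/(1-v)$ has eigenvalue $4$ on $k$, eigenvalue $1$ on $\xi,\eta$, and eigenvalue $-2$ on $b,c,\sigma$. For $e$ tangent to the sphere, $\nabla_ee_r=\sqrt v\,e/r$ and $\nabla_ee_t=0$. Keep only the derivatives in these directions in $r^2(|\nabla h|^2-2\langle\Ro h,h\rangle)$, and integrate over the unit sphere. The result is the integral of
\begin{align*}
q={}&(2N+4)c^2-8\sqrt v\langle dc,\xi\rangle+(2N-4+4v)|\xi|^2\\
&+(N-2)|\sigma|^2+8\sqrt v\langle\operatorname{div}\sigma-dz,\eta\rangle+(2N-4+12v)|\eta|^2\\
&+12Nk^2+8(N+2-2v)kz+(2N+4)z^2 .
\end{align*}
Here $\|dc\|^2=N\|c\|^2$, $\|dz\|^2=N\|z\|^2$ and $\|\operatorname{div}\sigma\|^2=\frac12(N-2)\|\sigma\|^2$. The first line has non-negative integral. For $j\ge2$, completing the squares in $\sigma,\eta,k$ bounds the rest below by
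$$\Big(2N+4-\frac{4(N+2-2v)^2}{3N}-\frac{8Nv}{N-2+2v}\Big)\|z\|^2 .$$
The coefficient equals $8(1-v)^2(4-v)/(18+9v)$ for $N=6$, and is at least $\frac23N-6$ for $N\ge12$. Thus $\int q\ge0$ if $j\ge2$, and also if $k=b=0$. In these cases $\int\langle Ph,h\rangle=0$ gives $\nabla_rh=0$, so $h=0$. This includes all axial modes, and all modes which are independent of $t$ and odd under $t\mapsto-t$.

For the polar modes with $j\le1$ we use a classical local result \cite[Appendix G]{ze}, \cite[Section VIII]{mp}: on $r>2$, such a solution of the linearized vacuum equations is a Lie derivative of the metric plus a variation of the mass. It applies to each Fourier mode in $t$ after the substitution $t\mapsto it$. The variation of the mass is $2\gS-\mathcal L_{r\partial_r+t\partial_t}\gS$.

Suppose that $h$ has non-zero frequency, or that $j=1$. Then $h=\mathcal L_Y\gS$ on $r>2$, where $Y$ can be taken of the same type and frequency as $h$. We have $\nabla^*\nabla Y=0$ and $\operatorname{div}Y=0$. Along radial geodesics, $Y$ solves the Jacobi equation with a bounded source. It is therefore bounded near $r=2$ and grows polynomially.

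If the frequency is non-zero, the average $F(r)$ of $|Y|^2$ is subharmonic, and $\Delta F\ge cF$ for large $r$. Hence $F\to0$, and $F=0$ by the maximum principle.

In the static case with $j=1$, write $Y^\flat=\alpha(r)f\,dr+u(r)\,df$, where $f$ is a first spherical harmonic. The radial component of $\delta dY^\flat=0$ gives $\alpha=u'$. So $Y=\nabla(uf)$ with $uf$ harmonic and bounded near $r=2$. This makes $u$ a multiple of $r-1$.

In the static case with $j=0$, we have $h=a\gS+\mathcal L_{f(r)\partial_r+ct\partial_t}\gS$ for constants $a,c$. Since $h$ is trace-free, bounded and decaying, $a=-2c$ and $f=c(r-8r^{-2})$. At $r=2$ the $e_t^2$ and $e_r^2$ components are $3c$ and $c$. Smoothness forces $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
All constants are independent of $L$ and of the parameter $p$ introduced below. Fix a cutoff function $\psi$ equal to $1$ on $(-\infty,1]$ and to $0$ near $[2,\infty)$.

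\step{Step 1. Approximate solutions.}
At each cusp put $\mu=\gamma+L\beta$ and $s=4\pi/(3|\mu|)\asymp L^{-1}$. Take Euclidean coordinates $\theta,\xi_1,\xi_2$ for $s^2g_T$, with $\partial_\theta$ parallel to $\mu$ and $\partial_{\xi_2}$ normal to the fibres. The cusp metric is $y^{-2}dy^2+y^2(d\theta^2+d\xi^2)$ for $0<y\le1/s$. As in \cite{an}, replace it by
$$\bar g=U^{-1}dy^2+U\,d\theta^2+y^2d\xi^2,\qquad U=y^2-\psi(2sy)/y,\qquad1\le y\le1/s .$$
This is a smooth metric on $D(\mu)$. It has $Ric=-3\bar g$, except for an error $O(L^{-3})$ where $y\ge1/(2s)$.

The translation $\beta$ is the time one flow of a Killing field $J=J_0\partial_\theta+J_1\partial_{\xi_1}$, defined up to sign. Since $L\beta=\mu-\gamma$,
$$|J|^2=J_0^2U+J_1^2y^2,\qquad |J_0|\asymp L^{-1},\qquad|J_1|\asymp L^{-2}.$$
The period of $\xi_2$ is $\asymp L^{-1}$. At a cusp chosen for surgery, let $Q$ be the compact $3$-manifold of $J$-orbits within distance $1/L$ of the core. An orbit $p\in Q$ has length $\ell(p)\asymp L^{-2}$, and
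\begin{equation}\label{well}
\ell^2|_{\partial Q}\ge\min_Q\ell^2+cL^{-4}.
\end{equation}

Put $m=\ell(p)/8\pi$. Choose a point $\hat p$ of the orbit and an orthonormal basis $e_a$ of $J^\perp$ there. Let $\Psi_p(t,x)$ be the image of $\exp_{\hat p}(m\sum x_ae_a)$ under the time $t/8\pi$ flow of $J$. On the universal cover of the tube of radius $2/L$, the metric $L^2\bar g$ and the field $LJ$ have bounded derivatives, and the length of $LJ$ is bounded below. Hence $\Psi_p$ embeds $\{|x|\le cL\}$, and
\begin{equation}\label{chart}
m^{-2}\Psi_p^*\bar g=dt^2+dx^2+k_0(x/L),\qquad k_0(0)=0 .
\end{equation}
Here $k_0$ and $\log m$ have bounded derivatives in $x/L$ and in the frame $(\hat p,e_a)$, the latter measured by $L^2\bar g$.

Let $\mathcal N$ be the region $r\le2\sqrt L$ of the Schwarzschild space. Replace the tube $|x|\le2\sqrt L$ by $\mathcal N$, with the metric
$$\psi(r/\sqrt L)\,m^2\gS+\big(1-\psi(r/\sqrt L)\big)\Psi_p^*\bar g .$$
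A different frame changes $\Psi_p$ by an isometry of $\gS$. Doing this at all the chosen cusps gives a smooth family of metrics $g_p$ on copies of $Z_L$, where $p$ now ranges over the product of the spaces $Q$. We also write $\mathcal N$ for the union of the inserted regions.

\step{Step 2. The action.}
Let $\mathcal S(g)=\int(s_g+6)\,d\mu_g$ and $\bar h=h-\frac12(\operatorname{tr}h)g$. The gradient of $\mathcal S$ is $-\bar E$, where $E=Ric+3g$. From $s_{\bar g}=-(y^2U)''/y^2$ we get
\begin{equation}\label{act0}
\mathcal S(\bar g)=-6\vol X+\sum_{\rm cusps}s^3\vol T .
\end{equation}
On $\sqrt L\le r\le2\sqrt L$ we have $m^{-2}g_p=dt^2+dx^2+k$ with $\partial^ik=O(L^{-(1+i)/2})$. Up to $O(L^{-1/2})$, the total scalar curvature of this shell is the flux of $\operatorname{div}k-d\operatorname{tr}k$ through its boundary. The outer flux is $O(L^{-1/2})$, by the divergence theorem applied to \eqref{chart}. On the inner boundary $k=2r^{-1}(dr^2-dt^2)+O(r^{-2})$, which contributes $-64\pi^2+O(L^{-1/2})$. The remaining terms in the action are $O(m^4L^{3/2})$. Therefore
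\begin{equation}\label{act}
\mathcal S(g_p)=\mathcal S(\bar g)-\sum\ell(p)^2+o(L^{-4}).
\end{equation}

\step{Step 3. Norms.}
Let $d$ be the minimum of $1$, of $L^{-2}$ plus the distance to the spheres $r=2$, and of $L^{-1}$ plus the distance to the cores without surgery. Put
$$w=\begin{cases}L^{-1}d^{-1/2}&\text{where }d\le1/L,\\ L^{-1/2}y^{-3/2}&\text{on the rest of the filled cusps},\\ L^{-2}&\text{elsewhere.}\end{cases}$$
Then $|\nabla^iRm|\le C_id^{-2-i}$, $cL^{-2}\le w\le C$, and
\begin{equation}\label{vol}
\vol B(x,d/2)\asymp L^{-4}d^2w^{-2},\qquad\int w^2d^{-2}\le CL^{-4}\log L .
\end{equation}
Let $|\cdot|_{k,\alpha}$ be the local H\"older norms at scale $d$, computed after pulling back by the exponential map. Define
$$\|h\|_2=\sup w^{-1}|h|_{2,\alpha},\qquad\|f\|_0=\sup w^{-1}d^2|f|_{0,\alpha}.$$
On the gluing shell, $d^2|E|_{0,\alpha}\le CL^{-1/2}$ and $w\asymp L^{-1/4}$. Elsewhere $d^2|E|_{0,\alpha}\le CL^{-3}$. Hence
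\begin{equation}\label{err}
d^2|E(g_p)|_{0,\alpha}\le CL^{-1/2},\qquad\|E(g_p)\|_0\le CL^{-1/4}.
\end{equation}

We claim that for every function $u$, and so for every tensor,
\begin{equation}\label{hardy}
\begin{gathered}
\|u/d\|_{L^2}\le C\log L\,\|u\|_{H^1},\qquad\|u/d\|_{L^2(\mathcal N)}\le C\|u\|_{H^1},\\
\|u\|^2_{L^2(d\le\varepsilon)}\le C\varepsilon\|u\|_{H^1}^2 .
\end{gathered}
\end{equation}
Divide each filled cusp into $O(\log L)$ shells $A_j$, numbered outwards, on which first $d$ and then $y$ doubles. Let the last one be the thick part of $X$. The Poincar\'e and mean value inequalities hold uniformly on the balls $B(x,d/2)$, since they need only a lower Ricci bound \cite{sc}. Each $A_j\cup A_{j+1}$ is covered by a connected chain of boundedly many such balls. Comparing consecutive averages and using \eqref{vol} gives
$$\|u/d\|_{L^2(A_j)}\le C\sum_{i\ge j}\frac{w_i}{w_j}\,e_i,\qquad\sum e_i^2\le C\|u\|_{H^1}^2,$$
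where $e_i$ is the $H^1$ norm on the $i$-th chain. We always have $w_i\le Cw_j$, which gives the first inequality. For $A_j$ meeting $\mathcal N$ we have $w_i/w_j\le C(2^{(j-i)/2}+L^{-1/4})$, which gives the second. The third follows from $\sum_{i\ge j}(w_i/w_j)^2\le C(1+|\log d_j|)$.

\step{Step 4. The linear problem.}
Integrating $|\nabla h|^2\ge\nabla_kh_{ij}\nabla_ih_{kj}$ gives Koiso's inequality (cf.\ \cite{be})
$$\int\langle Ph,h\rangle\ge-\int\langle Ric\circ h+\Ro h,h\rangle .$$
For $U=y^2-1/y$ the eigenvalues of $\Ro$ are $-3$, $1-y^{-3}$, $1+\frac12y^{-3}$ and $1+2y^{-3}$. So outside $\mathcal N$ the right side has a non-negative integrand, which is at least $c_\varepsilon|h|^2$ where $d\ge\varepsilon$. The curvature is bounded outside $\mathcal N$ and is $O(d^{-2}r^{-1})$ on $\mathcal N$. Thus
$$I(h)=\int\langle Ph,h\rangle+C\int_{\mathcal N}d^{-2}r^{-1}|h|^2$$
dominates both $c_\varepsilon\|h\|^2_{L^2(d\ge\varepsilon)}$ and $\|h\|_{H^1}^2-C\|h\|_{L^2}^2$. By \eqref{hardy} with a small fixed $\varepsilon$,
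\begin{equation}\label{coer}
I(h)\ge c\|h\|_{H^1}^2 .
\end{equation}

On each component of $\mathcal N$ put $o_a=\psi(r/2)\kappa_a$. We write $\lambda\cdot o$ for linear combinations of all these tensors. Consider the problem
\begin{equation}\label{lin}
Ph=f+\lambda\cdot o,\qquad\int\langle h,o_a\rangle=0\ \text{ for all }a .
\end{equation}
We claim that $L^2\|h\|_{H^1}+|\lambda|\le CL^2\|f\|_{H^{-1}}$ for large $L$. Otherwise there is a sequence with $L\to\infty$, left side $1$, and $L^2\|f\|_{H^{-1}}\to0$. By \eqref{hardy}, on each component of $\mathcal N$ the tensors $m^{-2}h$ subconverge weakly to a finite energy solution of $Ph_\infty=\lambda_\infty\cdot o$ for $\gS$. Pairing with the $\kappa_a$ gives $\lambda_\infty=0$. Lemma \ref{schw} and the constraints then give $h_\infty=0$. By Rellich's theorem and \eqref{hardy}, $L^4I(h)\to0$. This contradicts \eqref{coer}.

Problem \eqref{lin} has index zero, so it is uniquely solvable. By \eqref{vol} and \eqref{hardy},
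$$L^2\|f\|_{H^{-1}}\le C(\log L)^{3/2}\|f\|_0,$$
and the quadratic mean of $h$ on $B(x,d/2)$ is at most $CwL^2\log L\,\|h\|_{H^1}$. The mean value inequality and Schauder estimates give
\begin{equation}\label{inv}
\|h\|_2+|\lambda|\le C(\log L)^3\|f\|_0 .
\end{equation}

\step{Step 5. The reduced action.}
Norms and operators still refer to $g_p$. Put
$$\omega=\delta\bar h,\qquad\mathcal A_p(h)=\mathcal S(g_p+h)-\frac12\int|\omega|^2 .$$
Let $-\mathcal E$ be the $L^2(g_p)$-gradient of $\mathcal S$ at $g_p+h$. The gradient of $\mathcal A_p$ is $-\overline{\Phi(h)}$, where
$$\Phi(h)=\bar{\mathcal E}+\delta^*\omega=E(g_p)+\tfrac12Ph+E(g_p)*h+\mathcal Q(h).$$
Since $w\le C$, for small $h,h'$ the remainder satisfies
$$\|\mathcal Q(h)-\mathcal Q(h')\|_0\le C(\|h\|_2+\|h'\|_2)\|h-h'\|_2 .$$
By \eqref{err}, \eqref{inv} and the contraction principle, there is a unique $h=h_p$ with
$$\Phi(h)=\lambda\cdot o,\qquad\int\langle h,o_a\rangle=0,\qquad\|h\|_2<L^{-1/5}.$$
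It is smooth and depends smoothly on $p$. By \eqref{vol},
$$|\mathcal A_p(h_p)-\mathcal S(g_p)|\le CL^{-2/5}L^{-4}\log L=o(L^{-4}).$$
Hence \eqref{well} and \eqref{act} show that $p\mapsto\mathcal A_p(h_p)$ has an interior maximum. Fix such a point $p$.

\step{Step 6. The multipliers vanish.}
The Bianchi identity for $g_p+h$ gives $|\delta\mathcal E|\le C|\nabla h||\mathcal E|$. Pair the equation $\mathcal E=\lambda\cdot o-\overline{\delta^*\omega}$ with $\delta^*\omega$, and use
$$2\int\langle\overline{\delta^*\omega},\delta^*\omega\rangle=\int|\nabla\omega|^2-Ric(\omega,\omega).$$
Since $d|\nabla h|\le CL^{-1/5}$, the error terms are absorbed by \eqref{err} and \eqref{hardy}. We obtain
\begin{equation}\label{gauge}
\|\omega\|_{H^1}+\|\mathcal E\|_{L^2}\le C|\lambda| .
\end{equation}

Move $\hat p$ at one cusp with velocity $me_a$. Identify the nearby manifolds by the identity of the Schwarzschild space on $r\le4$, and by the identity of the Dehn filling outside $r\le5$. Then $\dot g_p$ is supported in $\mathcal N$, and \eqref{chart} gives, in the norm of $\gS$,
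$$m^{-2}\dot g_p=-\mathcal L_{Y_a}\gS+O(L^{-1}).$$
Here $Y_a$ is a fixed vector field, equal to $0$ for $r\le4$ and to $\partial_{x_a}$ for $r\ge5$. The same bound holds for $r\nabla$ of the error. In particular the error is $O(L^{-1/4})$ in $L^2(\mathcal N,\gS)$.

The constraints do not change under this variation, so $\dot h_p$ does not contribute to the derivative of $\mathcal A_p(h_p)$. At fixed $h$, the derivative of $\int|\omega|^2$ is at most
$$C\int_{\mathcal N}|\omega|\big(|\dot g_p||\nabla h|+|\nabla\dot g_p||h|\big)\le Cm^2L^{-1/5}|\lambda|,$$
by \eqref{hardy} and \eqref{gauge}. As $p$ is critical, $\int_{\mathcal N}\langle\mathcal E,\mathcal L_{Y_a}\gS\rangle=o(|\lambda|)$.

Suppose that $\lambda\ne0$ along a sequence $L\to\infty$. Divide by $|\lambda|$ and take weak limits at a cusp where the multiplier is largest. On the Schwarzschild space we obtain a divergence-free $L^2$ tensor
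$$\mathcal E_\infty=\lambda_\infty\cdot o-\overline{\delta^*\omega_\infty},\qquad\lambda_\infty\ne0,$$
which is orthogonal to each $\delta^*Y_a$. Both $\omega_\infty$ and $Y_a-\nabla u_a$ have finite energy. Integration by parts shows that $\mathcal E_\infty$ and $\overline{\delta^*\omega_\infty}$ are orthogonal to each $\kappa_a$. Hence $\lambda_\infty=0$, a contradiction.

So $\lambda=0$ for large $L$. By \eqref{gauge}, $\omega=0$ and $g_p+h_p$ is Einstein. Its volume is $-\frac16\mathcal A_p(h_p)$, which is given by \eqref{act0} and \eqref{act}.
\end{proof}

\section{Hyperbolic manifolds adapted to a given four-manifold}\label{hyp}

The right-angled ideal $24$-cell in $\HH^4\subset\RR\oplus\RR^4$ is bounded by the hyperplanes normal to the vectors $(1,\pm e_i\pm e_j)$. Its facets are ideal octahedra. Write $n_1,\dots,n_4$ for $e_1\pm e_2$, $e_3\pm e_4$. Give the facets $\pm n_i$ colour $0$. Give the facets $\frac12(\pm n_1\pm n_2\pm n_3\pm n_4)$ colour $1$ or $2$, according to the parity of the signs. Facets of one colour are disjoint, and each edge lies in one facet of each colour. The ideal vertices correspond to the pairs of non-opposite facets of colour $0$. Their links are cubes whose opposite faces have equal colours.

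The reflection group tiles $\HH^4$ and maps onto $\ZZ_2^3$ by the colouring. The kernel $\Gamma$ is torsion-free, has only torus cusps, and has finite index in $O(4,1;\ZZ)$. Let $\Gamma^+\supset\Gamma$ be the group of symmetries of the tiling which preserve orientation and colours, and which move the central tile across an even number of walls of colour $1$ and of colour $2$.

A \emph{block} is a hyperbolic manifold $Y$ with locally convex boundary, glued from finitely many $24$-cells by colour-preserving isometries. Reflecting in its facets according to their colours gives a finite volume manifold $X(Y)$. It consists of eight copies of $Y$ and retracts onto $Y$. A cusp of $Y$ is \emph{interior} if its section is closed, and a \emph{box} if its section is a Euclidean box. It is a \emph{ring} if its section is a bundle over a circle whose fibre is a rectangle with sides of colours $1,2$. A ring is \emph{untwisted} if this bundle is a product. The next lemma is a version of the argument of \cite{alr}.

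\begin{lem}\label{hull}
Let $H\subset\Gamma^+$ be torsion-free and geometrically finite, with all cusps of rank three. Let $\mathcal C$ be a closed metric neighbourhood of the convex hull of an orbit. The intersection of the half-spaces of the tiling which contain $\mathcal C$ covers a block $Y\subset\HH^4/H$. Its cusps are interior or boxes, and its facets are finite polyhedra.
\end{lem}

\begin{proof}
Let $z$ lie in the domain of discontinuity. If $z$ is not an ideal vertex, a ray to $z$ crosses walls whose half-spaces shrink to $z$, and one of these misses $\mathcal C$. If $z$ is an ideal vertex, put it at $\infty$. Then $\mathcal C$ is bounded and lies between three pairs of vertical walls. In both cases a neighbourhood of $z$ meets finitely many tiles of the intersection. The conformal boundary is compact, so $Y$ has finitely many tiles. No non-trivial element of $H$ preserves a boundary wall, since the interior of $\mathcal C$ contains all axes and a horoball at each parabolic point.
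\end{proof}

We first find a hyperbolic manifold of infinite volume which carries the fundamental class of $M$.

\begin{prop}\label{spine}
Let $M$ be a closed oriented $4$-manifold and $G=\pi_1M$. There is a geometrically finite manifold $W=\HH^4/H$, with $H\subset\Gamma^+$, which has the following properties.
\begin{itemize}
\item[1.] The conformal boundary $\partial W$ is compact and connected. Every cusp section is a $3$-torus, with a chosen fibre lattice and a primitive vector $\gamma$ in that lattice.
\item[2.] The quotient of $\pi_1W$ by the normal closure of $\pi_1\partial W$ is $G$. The fibre lattices are trivial in $G$, and the cusp groups normally generate $G$.
\item[3.] Let $\hat W$ be $W\cup\partial W$ with the fillings $D(\gamma)$ attached. The map $\hat W/\partial W\to BG$ represents the class of $M$ in $H_4(BG;\ZZ)$. If $M$ is spin, then for suitable spin structures on $\hat W$ and $M$ the same holds in $\widetilde\Omega^{\rm spin}_4(BG)$.
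\end{itemize}
\end{prop}

\begin{proof}
Let $V\cong\ZZ_2^2$ be the group of even sign changes of $e_2,e_3,e_4$. It lies in $\Gamma^+$ and permutes the basis
$$v_1=(2,1,1,1),\ \ v_2=(2,1,-1,-1),\ \ v_3=(2,-1,1,-1),\ \ v_4=(2,-1,-1,1)$$
simply transitively. We use the cubical grid on $\RR^4$ defined by this basis, and the corresponding torus $T^4$.

\step{Step 1. A cubical spine.}
We first find a degree one map $M'\to M$ such that $w_2(M')=w_2(\mathcal F)$ for a flat $\RR^4$-bundle $\mathcal F$ with holonomy in $V$. If $M$ is spin, take $M'=M$ and $\mathcal F$ trivial. Otherwise add copies of $\cp$ and $\cpb$ until there is an oriented characteristic surface $F$ with trivial normal bundle. Replace $F\times D^2$ by the product of $F$ with a torus minus a disc. The two circles of the torus give classes $a,b\in H^1(M';\ZZ_2)$ with $a^2=b^2=0$ and $ab=w_2(M')$. The flat bundle they define has $w_2=a^2+ab+b^2$, as required.

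Choose a connected graph $\Theta\subset M'$ whose loops normally generate the kernel of $\pi_1M'\to G$. In the spin case let $\Theta$ be a point. Oriented $\RR^4$-bundles over a $3$-complex are classified by $w_2$, so the tangent bundle of $M'\setminus\Theta$ is isomorphic to $\mathcal F$. On an open manifold, such an isomorphism is homotopic to the covariant derivative of a section, by the theorem of Gromov and Phillips \cite{ph}. This gives an equivariant immersion of the $V$-cover of $M'\setminus\Theta$ into $\RR^4$.

Rescale the immersion so that the pulled back grid is fine. We obtain a finite connected union of cubes whose complement is connected, contains $\Theta$, and lies in a regular neighbourhood of $\Theta$. Collapse its $4$-cubes one at a time through free $3$-faces. Call the resulting $3$-complex $K$, and let $N$ be a thin regular neighbourhood of it.

The complement $M'\setminus K$ is connected and can be homotoped into $\Theta$. So $\partial N$ is connected, since otherwise a component would be non-separating and null-homologous. Also $M'\to BG$ factors up to homotopy through $N/\partial N$, and $\pi_1(N/\partial N)=G$. By general position, this group has a presentation with one generator for each $3$-cube and one relator for each $2$-cube of $K$.

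\step{Step 2. An embedding criterion.}
For $I\subset\{1,2,3,4\}$ with $|I|\le3$, let $\HH_I\subset\HH^4$ be the subspace through the centre of the $24$-cell tangent to the $v_i$, $i\in I$. Its Lorentzian form over $\QQ$ is $\langle-1,7\rangle$ if $|I|=1$ and $\langle-1,2,5\rangle$ if $|I|=2$. Both are anisotropic, the second because $2$ is not a square modulo $5$. If $|I|=3$ the form is isotropic: the span of $v_2,v_3,v_4$ contains $(2,1,-2,0)$, which has length $3$.

Fix a large integer $\nu$. Let $\Gamma_I$ consist of the elements of $\Gamma$ which are congruent to $1$ modulo $\nu$ and fix all vectors normal to $\HH_I$. It is an arithmetic lattice in $\HH_I$, cocompact exactly when $|I|\le2$. Inner products of integral normal vectors are preserved modulo $\nu$. Hence two $\Gamma_I$-translates of the hyperplanes $\HH_{I\setminus i},\HH_{I\setminus j}$ of $\HH_I$ coincide, or meet at the original angle, or are at a distance which tends to infinity with $\nu$. Tangency is excluded, because it would give a rational null vector for $\HH_{I\setminus i}$.

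Consider a connected complex $\Sigma$ with finitely many faces. Suppose that each face is a piece of a finite cover of some $\HH_I/\Gamma_I$, cut along hyperplanes of this kind. Suppose also that $\Sigma$ is immersed in $\HH^4/\Gamma^+$, and is locally congruent to unions of cones of the grid at the origin. We claim that for large $\nu$, independently of $\Sigma$:
\begin{itemize}
\item[(a)] $\pi_1\Sigma$ injects into $\Gamma^+$, and $\Sigma$ embeds in $W_\Sigma=\HH^4/\pi_1\Sigma$;
\item[(b)] $W_\Sigma$ is geometrically finite, and its cusps are those of the $3$-faces;
\item[(c)] $W_\Sigma$ is an open regular neighbourhood of $\Sigma$, and compact subsets of $W_\Sigma\setminus\Sigma$ can be pushed to the conformal boundary without meeting $\Sigma$.
\end{itemize}

Fix $R$. If $\nu$ is large, each $R$-ball in the universal cover $\tilde\Sigma$ lies in a ball $B(o,R')$ with $R'\le CR$ which develops onto a geodesic cone with apex $o$. Indeed, if a ball meets a closed face not containing its centre, the separation of the hyperplanes shows that a face of lower dimension than that of the centre passes nearby. Move the centre there and enlarge the ball. This happens at most three times.

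The intrinsic and extrinsic distances on these cones are uniformly comparable. So shortest paths in $\tilde\Sigma$ develop to $R$-local quasi-geodesics with fixed constants. For large $R$ these are global quasi-geodesics \cite[Chapter 3]{cdp}. Thus $\tilde\Sigma$ is embedded and quasiconvex, with constants independent of $R$. This proves (a). The convex core lies within bounded distance of $\Sigma$, which gives (b) \cite{bo}.

For (c) it suffices to see that, at any $x\notin\tilde\Sigma$, the directions to the nearest points of $\tilde\Sigma$ lie in an open hemisphere. The distance to $\Sigma$ then has a gradient-like flow. Beyond a fixed distance this follows from quasiconvexity. Within that distance all nearest points $x'$ lie in one of our cones. Either $x'=o$ or the triangle $xx'o$ has a right angle at $x'$, so its angle at $x$ is acute.

\step{Step 3. Replacing the cubes.}
By induction on $|I|$ we construct finite covers $B_I$ of $\HH_I/\Gamma_I$ which fit together like the coordinate tori $T^I\subset T^4$. Let $B_\emptyset$ be a point. Let $\Sigma_I$ be the union of the $B_J$, $J\subsetneq I$, glued along their common $B_{J'}$. It is compact, and Step 2 applies to it. Lemma \ref{hull} gives a block $Y\supset\Sigma_I$ with $\pi_1Y=\pi_1\Sigma_I$. Put
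$$B_I=\HH_I/(\Gamma_I\cap\pi_1X(Y)).$$
The complex $\Sigma_I$ embeds in $B_I$, since it embeds in $X(Y)$. If we always use the orbit of the centre and a common radius in Lemma \ref{hull}, the construction is $V$-equivariant.

The circle $B_{\{i\}}$ crosses $B_{I\setminus i}$ exactly once. So all orthants at the vertex lie in one component of $B_I\setminus\Sigma_I$. By induction every component reaches the vertex. Hence $B_I\setminus\Sigma_I$ is connected.

Let $\hat B_I$ be $B_I$ if $|I|\le2$, and any Dehn filling of it if $|I|=3$, chosen equivariantly. The retraction $X(Y)\to Y$ kills parabolic elements, so $H^1(\hat B_I;\ZZ_2)\to H^1(\Sigma_I;\ZZ_2)$ is onto. Orientable manifolds of dimension at most three are spin. We can therefore choose compatible spin structures on all the $\hat B_I$, by induction.

Let $B$ be the union of all the $B_I$, and $U$ a thin neighbourhood of it in $W_B$. The Pontryagin construction for its four two-sided hypersurfaces gives an equivariant map $\phi:U\to T^4$, transverse to each $T^I$, with $\phi^{-1}(T^I)=B_I$. The preimage of the vertex is one point. The map extends to the corresponding thickening $\hat U$ of $\bigcup\hat B_I$, which is a spin manifold.

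Form the fibre products over $T^4$ of the $V$-cover of $K\subset N$ with $B\subset U$, and divide by $V$. This gives a complex $K'$ inside a hyperbolic manifold $N'$, and a map $N'\to N$. Each open cube of $K$ is replaced by a connected face $B_I\setminus\Sigma_I$. Thus $N'\setminus K'$ is connected, and the faces of $K'$ give the same presentation of $G$ as those of $K$. Step 2 applies to $K'$. By (c), the conformal boundary of $W_{K'}$ is connected, and killing its fundamental group leaves $G$.

\step{Step 4. Closing the cusps.}
Each cusp of $W_{K'}$ has rank two. Put it at $\infty$. The limit set and $\tilde K'$ then lie in a vertical slab, and two distant vertical half-spaces on either side project to disjoint embedded ends of $W_{K'}$ \cite{bo}. Choose them so that their boundaries differ by a translation in $\Gamma$. Remove the two ends and glue the boundaries by this translation. Doing so at every cusp gives $W$.

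The cusps are now $3$-tori and $\partial W$ is compact and connected. Take the old cusp groups as fibre lattices, and the slopes of the $\hat B_I$ as the vectors $\gamma$. Loops in $W\setminus K'$ can still be pushed to $\partial W$, so the presentation of $G$ is unchanged. Fibres can be pushed off $K'$. Each new translation crosses one $3$-face once, and every $3$-face has a cusp. This proves 1 and 2.

The filled neighbourhood $\hat N'\subset\hat W$ maps to $N$ with degree one, and $\hat W/\partial W\to BG$ factors through $N/\partial N$. This proves the first part of 3.

In the spin case, $\hat N'\to N$ defines a class in $\Omega_4^{\rm spin}(N,\partial N)\cong MSpin^0(K)$. This class is pulled back from the one which $\hat U\to T^4$ defines on the $3$-skeleton of $T^4$. The map from $K$ factors through the $3$-skeleton of a large cube in $\RR^4$, which is homotopy equivalent to a wedge of $3$-spheres. Since $\Omega_3^{\rm spin}=0$, the class is determined by its degree. It is therefore the class of the identity of $N$.
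\end{proof}

Next we arrange that the fundamental group of the boundary can be killed by cusps. If $F$ is a facet of a block, the \emph{collar} $Q_F$ is the block obtained by placing one $24$-cell on each octahedron of $F$. Gluing it on along $F$ gives another block.

Suppose that $F$ is a finite polyhedron of colour $0$. The other facets of colour $0$ of $Q_F$ are of two kinds. Opposite each octahedron of $F$ is an octahedral \emph{top}. At each ideal vertex of $F$, with link an $a\times b$ rectangle, is a \emph{slab} $O_{a,b}$, the union of $ab$ octahedra around that vertex. We call this its \emph{main} vertex, and the opposite vertices of the octahedra its \emph{apexes}. The new cusps of $Q_F$ are boxes, also of two kinds. A \emph{top cusp} joins a top to a slab, at an apex. A \emph{middle cusp} lies over an edge of the tiling of $F$.

\begin{prop}\label{kill}
Let $W$ be as in Proposition \ref{spine}. There is an oriented block $Y$, whose interior is $W$ with $1$-handles added, with the following properties.
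\begin{itemize}
\item[1.] Its interior cusps are those of $W$, and its other cusps are boxes and rings. The boundary $\partial Y$ is connected, and $\pi_1\partial Y$ is normally generated by the loops of the untwisted rings.
\item[2.] The facets of colour $0$ are finite polyhedra, and any two are joined by a chain of boxes. Every other facet meets one of them.
\end{itemize}
\end{prop}

\begin{proof}
A \emph{necklace} in a block is a cyclic sequence of distinct facets of colour $0$, consecutive ones being joined by distinct boxes. It defines a loop in the boundary.

Take disjoint embedded loops which normally generate $\pi_1\partial W$. Let $Y_0\subset W$ be given by Lemma \ref{hull}. Projection along rays normal to the convex core identifies $\partial Y_0$, with its ideal vertices added, with $\partial W$. If $\mathcal C$ is large, the facets project to arbitrarily small sets. Approximate our loops by edge paths, replace each edge by its facet of colour $0$, and erase small cycles. The loops are now represented by disjoint necklaces.

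\step{Step 1. Words of necklaces.}
A \emph{bead} is a finite convex polyhedron tiled by octahedra, with faces coloured $1,2$, together with an ordered pair of distinct ideal vertices and a corner of the link of each. The two reflections $\rho_1,\rho_2$ of a rectangle generate a group $A\cong\ZZ_2^2$, which permutes its corners simply transitively.

Let $\mathcal G$ be the groupoid whose objects are the sizes $a\times b$ of rectangles, generated by a copy of $A$ at each object and by the isometry classes of beads, with these relations:
\begin{itemize}
\item[(i)] changing a corner multiplies a bead by the corresponding element of $A$, and exchanging the two vertices inverts it;
\item[(ii)] the word of any necklace in a finite convex polytope is trivial.
\end{itemize}
The word of a necklace is read by choosing matching corners at the two ends of each box.

There is a homomorphism $\mathcal G\to\ZZ_2^3$. It records the parities of the numbers of walls of colours $1$ and $2$ between the two corners, and it compares the orientations which these corners define. On a necklace it gives the two crossing parities and the orientation character of the loop. So it vanishes on necklaces of $Y_0$, because $H\subset\Gamma^+$. We claim that every closed word on which it vanishes is trivial.

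Given a bead $F$, join the octahedra at its two corners by a shortest path which alternates between octahedra and ideal vertices and avoids the two chosen vertices. Such a path exists, since adjacent octahedra share three vertices. It defines a necklace of tops and slabs through $F$ in $Q_F$. Hence
\begin{equation}\label{collar}
F=u_{a,b}\cdot(\text{tops, and slabs crossed from apex to apex})\cdot u_{a',b'}^{-1},
\end{equation}
where $u_{a,b}$ is a fixed bead on $O_{a,b}$, from the main vertex to a corner apex. In a closed word the factors $u_{a,b}$ cancel.

Apply \eqref{collar} to the slabs, with paths avoiding the main vertex. This leaves only slabs with $a,b\le2$. Apply it to $O_{2,2}$, with paths through vertices of size $2\times1$ or $1\times2$. We are left with a word in $A$ and four beads. These are an octahedron $t$ with two adjacent vertices, marked along their edge; an octahedron $s$ with two opposite vertices; and the double octahedra $x_1=O_{2,1}$ and $x_2=O_{1,2}$, with symmetrically marked apexes.

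The symmetries of these beads give $t^2=x_i^2=1$ and $\rho_1s=s\rho_2$. They also show that each $x_i$ commutes with one of $\rho_1,\rho_2$. In a single $24$-cell, the necklace $n_1,n_2,n_3$ gives $t^3=1$, so $t=1$. The necklace $n_2,n_1,-n_2,n_3,n_4$ then gives $s\in A$, so $\rho_1=\rho_2=:\rho$. The necklace through the four tops of the collar of $O_{2,2}$ gives $(x_1x_2)^2\in\langle\rho\rangle$. As $\rho$ reverses orientation, $(x_1x_2)^2=1$. Thus $x_1,x_2,\rho$ are commuting involutions, and they map to a basis of $\ZZ_2^3$. The claim follows.

\step{Step 2. Realizing a diagram.}
Take a van Kampen diagram for one of our necklaces. Each relation (i) involves two beads, so these relations string together into disjoint arcs. We obtain a graph in $S^2$, with one vertex for $Y_0$ and one for each polytope used in (ii). Its edges pair the beads by isometries. The elements of $A$ read along the whole boundary of any complementary region have product $1$.

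We may assume that the graph is connected. Indeed, suppose that two components border the same region, of size $a\times b$. In an edge of each, insert the collar of its bead and a mirror copy of that collar, glued along the other beads of \eqref{collar}. Both components now have an edge $u_{a,b}$ on this region. Reglue these two edges crosswise. This joins the components, and it preserves the product condition because $A$ is abelian.

Now glue the polytopes to $Y_0$ and to each other as the graph prescribes. Facets of colour $0$ are disjoint, so the result is a block. Each region is a disc and gives an untwisted ring. The loops of these rings normally generate the loops of the graph and the loop of the necklace. They preserve orientation, so the block is orientable. Doing this for all our necklaces gives a block $Y_1$ satisfying 1.

\step{Step 3. Thickening.}
Attach collars to all facets of colour $1$, then to all of colour $2$, then to all of colour $0$. Call the result $Y$. Its topology and its closed cusp loops are those of $Y_1$. Every boundary wall of its universal cover is disjoint from $\tilde Y_1$, so it is preserved by no loxodromic element. Hence each face of $Y$ is simply connected, or has cyclic fundamental group generated by a ring. The second case does not occur for facets of colour $0$.

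It follows that each facet has connected boundary. Each $2$-face is an ideal polygon with at most one puncture. Every edge lies in a facet of colour $0$ and so ends at boxes. Since $\partial Y$ is connected, the graph of edges and boxes is connected and meets every facet. This gives 2.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{proofs}

Write $S=S^2\times S^2$. We need two facts from surgery theory.

\begin{thm}[\cite{kr}]\label{kreck}
Let $Z,Z'$ be closed oriented $4$-manifolds with maps to $BG$ which induce isomorphisms of fundamental groups. Suppose that they are spin and bordant in $\Omega_4^{\rm spin}(BG)$, or that their universal covers are not spin and they are bordant in $\Omega_4(BG)\cong\ZZ\oplus H_4(BG)$. Then $Z\#aS\cong Z'\#bS$ for some $a,b$.
\end{thm}

The second fact is a bound on $a$ and $b$, given by Wall's argument \cite{wa}. Suppose that the bordism has $m$ handles, and that the inclusions of both ends induce isomorphisms on $\pi_1$. Then we may take $a,b\le m$. Indeed, cancel the $0$- and $5$-handles, and trade the $1$- and $4$-handles for $3$- and $2$-handles. The middle level is then obtained from either end by at most $m$ surgeries on null-homotopic circles. Under either hypothesis, each surgery adds a summand $S$.

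\begin{proof}[Proof of Theorem \ref{B}]
Take $Y$ from Propositions \ref{spine} and \ref{kill}, and attach a collar to each of its facets of colour $0$. Then attach $n$ further $24$-cells in a chain, each as the collar of a top of the previous collar. Call the block $Y^n$, and put $X_n=X(Y^n)$. Below, top and middle cusps are those of all the collars just attached. The retraction to the first copy of $Y^n$ plays no role; we simply single out this copy.

A box gives one torus cusp of $X_n$. It has a basis $b_0,b_1,b_2$, where $b_i$ is the product of the reflections in its two sides of colour $i$. An untwisted ring gives torus cusps with a similar basis, $b_0$ being the loop of the ring. A twisted ring gives torus bundles with monodromy $-1$ and fibre lattice $\langle b_1,b_2\rangle$. Define a closed manifold $Z^n$ by attaching:
\begin{itemize}
\item $D(b_0)$ at the top cusps;
\item $C(b_1,b_2)$ at the middle cusps and twisted rings;
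\item $C(b_0,b_1)$ at the other boxes and the untwisted rings;
\item at each interior cusp of the first copy of $Y^n$, a cap $C(\gamma,\beta)$ which kills the fibre lattice;
\item at each interior cusp of the other seven copies, a cap $C(\gamma,\zeta)$, where $\zeta$ generates the cusp group modulo the fibre lattice.
\end{itemize}

\step{Step 1. The fundamental group.}
Let $\Pi$ be the orbifold fundamental group of $Y^n$ with mirror boundary. Thus $\pi_1X_n$ is the kernel of $\Pi\to\ZZ_2^3$. The relations imposed at boxes and rings form a $\Pi$-invariant family. The untwisted rings kill $\pi_1\partial Y^n$. After that, $\Pi$ becomes the free product of $G$ with the right-angled Coxeter group on the facets. Killing $b_i$ at a box identifies the reflections in two facets of colour $i$. We check that all facets of one colour become identified.

For colour $0$, the top cusps connect all tops and slabs of one collar. By Proposition \ref{kill}, the older boxes connect the collars.

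For colour $2$, consider a collar $Q_F$. A new facet of colour $2$ lies over each triangle of colour $1$ in the tiling of $F$. Take an edge of such a triangle, and the middle cusp over it. If the edge lies on a face of $F$ of colour $2$, the cusp joins the new facet to the facet extending that face. Otherwise it joins the new facet to the one over the adjacent coplanar triangle. Every wall of colour $1$ in $F$ ends on faces of colour $2$, and $\partial F$ is connected. So the middle cusps identify all facets of colour $2$ which meet $Q_F$. Every facet meets a collar, and collars joined by a box share a facet of colour $2$. Colour $1$ is symmetric. In particular, $b_1$ at a top cusp is killed by the middle cusps of its own collar.

Thus $\Pi$ becomes $G*\ZZ_2^3$, and the remaining relations at boxes and rings already hold there. The group $\pi_1X_n$ becomes the free product of eight copies of $G$. By Proposition \ref{spine}, the interior caps kill seven of them and leave the first unchanged. Hence $\pi_1Z^n=G$.

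\step{Step 2. The bordism class.}
The map $Z^n\to BG$ can be taken constant outside the first copy of $\hat W$. That copy has only been altered by surgeries on circles which are trivial in $G$. So $Z^n$ represents the class of $M$ in $H_4(BG)$. The metric $\bar g$ of Section \ref{analysis} has $|W^+|=|W^-|$ at every point, since every point is fixed by a local orientation-reversing isometry. Surgery preserves the signature, and by Lemma \ref{caps} so does changing a slope from $\gamma$ to $\gamma+L\beta$ with $L$ even. Hence $\tau(Z^n)=0$.

Suppose that $M$ is spin. Extend the spin structure of $W$ over the $1$-handles. Realize $X_n$ in $Y^n\times\RR^3$ by the equations $x_i^2=f_i$, where $f_i$ is a defining function for the facets of colour $i$. This gives $X_n$ a spin structure. Each $b_i$ which is a product of two reflections is bounding, since it bounds a disc $x_i^2\le f_i$. At the interior cusps $\gamma$ is bounding. So in every cap $C$ one basis vector is bounding. Adding it to the other if necessary, we make both bounding. Then $Z^n$ is spin, and it is spin bordant to $M$ over $BG$ by Proposition \ref{spine}.

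In the non-spin case, fix one top cusp in a collar away from the chain. Its circle $b_1$ is null-homotopic. Perform surgery on it with the framing which adds a summand $\cp\#\cpb$. By Lemma \ref{caps} this attaches a cap $C$. We include this change in the definition of $Z^n$, and no longer count that cusp as a top cusp. The universal cover of $Z^n$ is then not spin.

In both cases Theorem \ref{kreck} gives $Z^0\#aS\cong M\#bS$ for some $a,b$.

\step{Step 3. Uniformity in $n$.}
Let $R_0\subset Z^n$ be a neighbourhood of the hypersurface over the last top, together with the fillings of its six cusps. We obtain $Z^{n+1}$ by replacing $R_0$ with a manifold $R_1$ having the same connected boundary. The pair $R_0,R_1$ does not depend on $n$, and both map trivially to $BG$.

By additivity, $R_0\cup-R_1$ has signature zero. It therefore bounds a simply connected $5$-manifold, which is spin in the spin case. There are only finitely many spin structures to consider. We get bordisms from $Z^n$ to $Z^{n+1}$ with fundamental group $G$ and a bounded number of handles.

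Each replacement adds eight $24$-cells and twelve caps $C$, so it raises the Euler characteristic by $32$. After enlarging $a$ and $b$, we have $Z^{n+1}\#aS\cong Z^n\#(a+16)S$ for every $n$. By induction,
\begin{equation}\label{stable}
Z^n\#jS\cong M\#(b-a+16n+j)S\qquad\text{for all }n\ge0,\ j\ge a .
\end{equation}

\step{Step 4. The Einstein metrics.}
Let $1\le j\le n$. Apply Theorem \ref{glue} to $X_n$ with a large even $L$. Perform surgery at all cusps where $Z^n$ has a cap $C$, using the bases above. At the top cusps take $(\gamma,\beta)=(b_0,b_1)$, and perform surgery at exactly $j$ of them.

By Lemma \ref{caps}, the caps $C$ do not depend on $L$. At each top cusp $b_1$ is null-homotopic, whichever slopes are used at the top cusps. So the Einstein manifold is $Z'\#jS$, where $Z'$ differs from $Z^n$ by having $D(b_0+Lb_1)$ in place of $D(b_0)$ at some top cusps. Two manifolds which differ in this way at one cusp become diffeomorphic after surgery on $b_1$, again by Lemma \ref{caps}. That surgery adds a summand $S$ to each. Changing one cusp at a time, we get $Z'\#jS\cong Z^n\#jS$.

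Thus $Z^n\#jS$ has an Einstein metric for every large even $L$. By Theorem \ref{glue}, the volumes take infinitely many values. Finally, the numbers $b-a+16n+j$ with $\max(a,1)\le j\le n$ include all large integers, so \eqref{stable} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose $p_0,q_0\ge1$ with $q_0-p_0=\tau(M)$. The manifold $M_0=M\#p_0\cp\#q_0\cpb$ has signature zero and its universal cover is not spin. Apply Theorem \ref{B}, and use $M_0\#S\cong M_0\#\cp\#\cpb$.
\end{proof}

\section{Related results}\label{related}

The equivariant obstructions of \cite{isu} also disappear after stabilization.

\begin{cor}
Let a finite group of order $d$ act freely on a closed oriented $4$-manifold $X$, preserving the orientation. For all large $p,q$ with $d(q-p)=\tau(X)$, the equivariant connected sum $X\#dp\,\cp\#dq\,\cpb$ has invariant Einstein metrics. In particular it has equivariant non-singular solutions of the normalized Ricci flow.
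\end{cor}

\begin{proof}
Apply Theorem \ref{A} to the quotient and lift the metrics.
\end{proof}

For $M=S^4$, one stabilization already suffices.

\begin{prop}
Each of $S^2\times S^2$ and $\cp\#\cpb$ carries Einstein metrics with $Ric=-3g$ of infinitely many different volumes.
\end{prop}

\begin{proof}
Ivan\v si\'c found a link of five tori in $S^4$ with hyperbolic complement $X$. By \cite[Theorem 1]{ma}, $\pi_1X$ is generated by meridians $a,b,c,d,e$. The cusp groups have the bases $a,[c,d],[b^{-1},e^{-1}]$ and their cyclic permutations. So each of the last four cusps has a basis element $\beta$ which is a commutator involving $a$. Use this $\beta$, let $\gamma$ be the meridian, and perform no surgery there. At the first cusp perform surgery, with $\beta=a$ and with $\gamma$ equal to $[c,d]$ or $[c,d]+a$. Let $L$ be even.

Let $\Sigma$ be the Dehn filling along $a$ and the four slopes $\gamma+L\beta$. Killing $a$ kills the four elements $\beta$, and then the other meridians. So $\Sigma$ is simply connected. By Lemma \ref{caps}, our two Einstein manifolds are $\Sigma\#S$ and $\Sigma\#\cp\#\cpb$, in some order.

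Changing one slope from $\gamma+L\beta$ to $\gamma$ keeps $\Sigma$ simply connected. It does not change this unordered pair of manifolds, since they are the two surgeries on $\beta$. After four changes, $\Sigma=S^4$.
\end{proof}

\noindent{\bf Remark.}
All the Einstein manifolds constructed here have signature zero, and the proof gives no explicit bound on the number of summands. We do not know whether the conclusion of Theorem \ref{B} holds for every $M$ of non-zero signature, or for every non-spin $M$ with spin universal cover.

\end{document}
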